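\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{problem}[theorem]{Problem}
\newtheorem{construction}[theorem]{Construction}

\newcommand{\Ga}{\Gamma}
\newcommand{\eps}{\varepsilon}
\newcommand{\OG}{\mathcal{OG}}
\newcommand{\bG}{\mathbf{G}}
\newcommand{\cE}{\mathcal{E}}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Alt}{Alt}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Cay}{Cay}
\DeclareMathOperator{\Cos}{Cos}
\DeclareMathOperator{\PSL}{PSL}
\DeclareMathOperator{\PSU}{PSU}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\Ad}{Ad}

\title[Half-arc-transitive graphs and cubic expanders]{Half-arc-transitive graphs and cubic expanders for the finite simple groups}
\author{Claude}
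\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine, apart from finitely many groups, which nonabelian finite simple groups are the full automorphism group of a connected half-arc-transitive graph of valency four. All of them are, except $\PSL_2(q)$, $\PSL_3(q)$ and $\PSU_3(q)$, and the graphs can be chosen to form a single family of expanders. The main step is to show that, for an absolute constant $\eps>0$, every nonabelian finite simple group has a Cayley graph of valency three which is an $\eps$-expander. This is the least possible valency in the theorem that simple groups are expanders. We also prove that, for simple groups of bounded Lie rank, all connected Cayley graphs of bounded valency and logarithmic girth are expanders.
\end{abstract}

\maketitle

\section{Introduction}

Al-bar, Al-kenani, Muthana, Praeger and Spiga \cite{AAMPS} proposed to study edge-transitive oriented graphs of valency four through a subfamily of basic graphs. The first step of their programme concerns the basic graphs of quasiprimitive type, which are built from finite simple groups. This leads to two questions. Which simple groups give graphs that are actually half-arc-transitive? How well connected can these graphs be? We answer the second question for all simple groups, and the first for all but finitely many.

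\subsection*{Oriented graphs.}
Graphs are finite and simple, groups act on the right, and simple groups are finite and nonabelian. A graph $\Ga$ is \emph{$G$-oriented} if $G\leq\Aut(\Ga)$ is transitive on vertices and on edges but not on arcs. It is \emph{half-arc-transitive} if it is $\Aut(\Ga)$-oriented. As in \cite{AAMPS}, $\OG(4)$ denotes the family of pairs $(\Ga,G)$ with $\Ga$ connected, $G$-oriented and of valency $4$. Every such pair is a normal cover of a basic pair, and a pair in which $G$ is simple is basic of quasiprimitive type.

For $H\leq G$ and $g\in G$, the coset graph $\Cos(G,H,g)$ has the cosets $Hx$ as vertices, with $Hx$ adjacent to $Hy$ when $yx^{-1}\in HgH\cup Hg^{-1}H$. A \emph{$(2,*)$-pair} of a simple group $T$ is a generating pair $(h,g)$ in which $h$ is an involution. It gives two graphs,
\[
\Ga(h,g)=\Cos(T,\langle h\rangle,g)\qquad\text{and}\qquad C(h,g)=\Cay(T,\{h,g,g^{-1}\}).
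\]
The second is cubic. Since $\langle g,g^h\rangle$ is normal in $T$ it equals $T$, and so $(\Ga(h,g),T)\in\OG(4)$ by \cite[Lemma 5.2]{AAMPS}.

\subsection*{Expanders.}
A regular graph of valency $d$ is an \emph{$\eps$-expander} if the second largest eigenvalue of its adjacency matrix is at most $(1-\eps)d$. For $\eps>0$ such a graph is connected.

\begin{theorem}\label{thm:hat}
There are absolute constants $\eps>0$ and $n_0$ such that the following are equivalent for every simple group $T$ with $|T|>n_0$.
\begin{enumerate}
\item[(a)] $T$ is the full automorphism group of a connected half-arc-transitive graph of valency $4$.
\item[(b)] $T$ is the full automorphism group of a half-arc-transitive $\eps$-expander of valency $4$.
\item[(c)] $T$ is not isomorphic to $\PSL_2(q)$, $\PSL_3(q)$ or $\PSU_3(q)$ for any $q$.
\end{enumerate}
\end{theorem}

The expansion in Theorem~\ref{thm:hat} comes from the next result, which has no exceptions.

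\begin{theorem}\label{thm:cubic}
There is an absolute constant $\eps>0$ such that every simple group has a $(2,*)$-pair $(h,g)$ for which the cubic Cayley graph $C(h,g)$ and the basic oriented graph $\Ga(h,g)$ are both $\eps$-expanders.
\end{theorem}

The pairs are obtained in two ways, as summarised in Table~\ref{tbl}. For groups of bounded rank we use the following general criterion. The \emph{rank} of a group of Lie type means the rank of the ambient algebraic group.

\begin{theorem}\label{thm:girth}
For all $r\geq1$, $d\geq3$ and $c>0$ there is $\eps>0$ with the following property. If $T$ is a simple group of Lie type of rank at most $r$, then every connected Cayley graph of $T$ with valency $d$ and girth at least $c\log|T|$ is an $\eps$-expander.
\end{theorem}

\begin{table}[ht]
\begin{center}
\begin{tabular}{lll}
\hline
Large simple group $T$ & Pair $(h,g)$ & $\Ga(h,g)$\\ \hline
alternating, or classical of large rank & Construction~\ref{con:large} & half-arc-transitive\\
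$\PSL_2(q)$, $\PSL_3(q)$, $\PSU_3(q)$ & $g$ random & arc-transitive\\
other groups of bounded rank & $g$ random & half-arc-transitive\\ \hline
\end{tabular}
\caption{The expanders in Theorems~\ref{thm:hat} and~\ref{thm:cubic}}\label{tbl}
\end{center}
\end{table}

\begin{remark}
(i) Valency three is best possible in Theorem~\ref{thm:cubic}. The theorem also shows that every simple group $T$ has a cubic Cayley graph of diameter $O(\log|T|)$.

(ii) In bounded rank we prove more. For every involution $h$, the proportion of elements $g$ for which $C(h,g)$ and $\Ga(h,g)$ are $\eps$-expanders tends to $1$ as $|T|\to\infty$, where $\eps$ depends only on the rank.

(iii) Theorems~\ref{thm:hat} and~\ref{thm:cubic} depend on the classification of the finite simple groups. We have not computed $\eps$ or $n_0$. The implication (a)$\Rightarrow$(c) holds for all $T$, but we do not know the list of small groups for which its converse fails.
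\end{remark}

\begin{problem}
Find all simple groups satisfying condition (c) of Theorem~\ref{thm:hat} but not condition (a).
\end{problem}

\section{Brief comments on earlier work}

\subsection{Automorphism groups of half-arc-transitive graphs}
Most work on this subject prescribes the vertex stabiliser. Maru\v{s}i\v{c} and Nedela \cite{MN2} showed that it is a concentric $2$-group. Examples with large stabilisers, often with alternating automorphism groups, were constructed in \cite{Mar,SX,XZZ}, and Zhou \cite{Zhou} proved that every nontrivial concentric group occurs. In Theorem~\ref{thm:hat} we prescribe the whole group instead. Our use of subgroups of prime power index to control automorphisms follows a method that is standard for Cayley graphs of simple groups, see for example \cite{FLX}.

\subsection{Regular maps}
The graph $\Ga(h,g)$ is the medial graph of an orientably regular map with rotation group $T$, see \cite{MN1}. We call a $(2,*)$-pair \emph{reversible} if some automorphism of $T$ fixes $h$ and maps $g$ to $g^{-1}$, and \emph{self-dual} if some automorphism fixes $h$ and maps $g$ to $hg$ or $hg^{-1}$. We call it \emph{asymmetric} if it is neither. Leemans and Liebeck \cite{LL} proved that every simple group other than $\Alt(7)$, $\PSL_2(q)$, $\PSL_3(q)$ and $\PSU_3(q)$ has a $(2,*)$-pair which is not reversible. We use this theorem for groups of bounded rank. That all pairs are reversible in the three infinite families is also known, see \cite{Sin,BC} and the discussion in \cite{LL}. We include a short uniform proof.

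\subsection{Simple groups as expanders}
Babai, Kantor and Lubotzky \cite{BKL} found seven generators giving logarithmic diameter for each simple group, and conjectured that boundedly many generators can give expanders. Kantor \cite{Kan} obtained cubic graphs of logarithmic diameter for linear groups of large dimension. The conjecture was proved by Kassabov, Lubotzky and Nikolov \cite{KLN,Kas,Lub}, and by Breuillard, Green and Tao \cite{Suz} for the Suzuki groups, with an absolute bound on the number of generators. Two generators suffice in bounded rank, by Breuillard, Green, Guralnick and Tao \cite{BGGT}, and for an infinite family of alternating groups, by Caprace and Kassabov \cite{CK}. To our knowledge neither valency three nor valency four had been attained for all simple groups.

In large rank we start from the generators of \cite{KLN}. We store them in a single involution and recover them as commutators of its shifts, a device going back to the embedding theorem of B.~H. and H.~Neumann \cite{NN}. Transferring expansion through bounded products of subgroups is the method of \cite{KLN}.

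For $\mathrm{SL}_2(p)$, the criterion in Theorem~\ref{thm:girth} is due to Bourgain and Gamburd \cite{BG}, and we use their general method. The hypothesis of that method which has to be checked is that a random walk does not concentrate on a subgroup. In \cite{BGGT} this is done for random pairs by means of strongly dense free subgroups. We deduce it from the girth alone, by passing to products of an almost invariant measure. This is a finite version of an argument of Furstenberg \cite{Fur}. For related ideas see Shalom \cite{Sha}, and the work of Becker and Breuillard \cite{BB} on uniform expansion.

\section{Coset graphs in $\OG(4)$ and their automorphism groups}

The following description is due to Maru\v{s}i\v{c} and Nedela \cite{MN2}. It can also be read off from the proof of \cite[Lemma 6.2]{AAMPS}.

\begin{lemma}\label{lem:conc}
Let $(\Ga,G)\in\OG(4)$ and let $H$ be a vertex stabiliser. Then $|H|=2^s$ with $s\geq1$, and there are $g\in G$ and involutions $h_1,\dots,h_s$ such that $h_{i+1}=h_i^g$ for $i<s$, $H=\langle h_1,\dots,h_s\rangle$ and $\Ga\cong\Cos(G,H,g)$. In particular $G=\langle h_1,g\rangle$.
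\end{lemma}

\begin{lemma}\label{lem:module}
If $G$ is simple in Lemma~$\ref{lem:conc}$, then every nontrivial irreducible $\mathbb F_2G$-module $M$ has dimension greater than $s$.
\end{lemma}

\begin{proof}
Put $U_j=\sum_{i\leq j}M(h_i-1)$. Then $U_1\neq0$ because $M$ is faithful, and $U_s\neq M$ because $H$ is a $2$-group. If $U_j=U_{j+1}$ for some $1\leq j<s$, then $U_jg\leq U_{j+1}=U_j$. Also $U_j$ is $h_1$-invariant since it contains $M(h_1-1)$. This contradicts irreducibility. Hence $0<U_1<\dots<U_s<M$.
\end{proof}

\subsection{The three exceptional families}

\begin{proposition}\label{prop:exc}
Let $T$ be one of the simple groups $\PSL_2(q)$, $\PSL_3(q)$, $\PSU_3(q)$. Then every $(2,*)$-pair of $T$ is reversible, and $\Ga$ is arc-transitive whenever $(\Ga,T)\in\OG(4)$.
\end{proposition}

\begin{proof}
Lift a $(2,*)$-pair to matrices $\hat h,\hat g$ of determinant $1$, taking $\hat h$ to be an involution in dimension $3$. These matrices act irreducibly on the natural module $V$, extended to the algebraic closure. In each case $\hat h$ has an eigenspace of codimension $1$. So $v\hat h=\lambda v+f(v)e$ for a scalar $\lambda$, a vector $e\neq0$ and a linear form $f\neq0$.

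The span of the vectors $e\hat g^i$ and the subspace $\{v\mid f(v\hat g^i)=0\text{ for all }i\}$ are invariant under $\hat h$ and $\hat g$. Hence they are $V$ and $0$, respectively. It follows that $B(e\hat g^i,e\hat g^j)=f(e\hat g^{i+j})$ defines a nondegenerate symmetric bilinear form on $V$. Clearly $\hat g$ is self-adjoint, and so is $\hat h$ because $B(v,e)=f(v)$. The automorphism $x\mapsto(x^*)^{-1}$ of $\mathrm{GL}(V)$ therefore inverts $\hat h$ and $\hat g$. It induces an automorphism of $T$ fixing $h$ and inverting $g$.

Now let $(\Ga,T)\in\OG(4)$, with notation as in Lemma~\ref{lem:conc}. Take an automorphism fixing $h_1$ and inverting $g$, and follow it by conjugation by $g^{s-1}$. The result inverts $g$ and maps $h_i$ to $h_{s+1-i}$. So it normalises $H$ and interchanges $HgH$ and $Hg^{-1}H$. It induces an automorphism of $\Ga$ interchanging the two $T$-orbits on arcs.
\end{proof}

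\subsection{The full automorphism group}

\begin{proposition}\label{prop:aut}
Let $(h,g)$ be an asymmetric $(2,*)$-pair of a simple group $T$ with $|T|>11664!$. If $T=\Alt(m)$, suppose also that $h$ moves at most $m/2$ points. Then $\Aut(\Ga(h,g))=T$, so $\Ga(h,g)$ is half-arc-transitive.
\end{proposition}

\begin{proof}
Write $\Ga=\Ga(h,g)$, $A=\Aut(\Ga)$ and $H=\langle h\rangle$, and let $v$ be the vertex $H$.

We first show that $N_A(T)=T$. An element $a\in N_A(T)$ fixing $v$ induces an automorphism $\alpha$ of $T$ fixing $h$, and it acts on vertices by $Hx\mapsto Hx^\alpha$. Thus $g^\alpha\in HgH\cup Hg^{-1}H$. Replacing $a$ by $ah$ if necessary, we have $g^\alpha\in\{g,hg,g^{-1},hg^{-1}\}$. By asymmetry $g^\alpha=g$, so $a=1$. As $T$ is vertex-transitive, $N_A(T)=T$.

Suppose that $A\neq T$, and choose $B\leq A$ containing $T$ as a maximal subgroup. Then $T$ is core-free in $B$, $B=TB_v$ and $|B:T|=|B_v|/2$. If $B_v$ is not a $2$-group then, by connectivity, it induces a $3$-cycle on the neighbours of $v$. Since $h$ induces a double transposition, $B$ is then $2$-arc-transitive. For valency $4$ this implies $|B_v|\leq2^43^6=11664$ (see \cite{Pot}), so $|B|\leq 11664!$, a contradiction. Hence $|B:T|=2^a$ with $a\geq1$. Let $M$ be a minimal normal subgroup of $B$. Then $B=MT$, and $M\cap T$ is $T$ or $1$.

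If $M\cap T=T$ then $B$ is simple. In Guralnick's list \cite{Gur} of subgroups of prime power index in simple groups, those of $2$-power index are the point stabilisers in $\Alt(2^a)$ and certain parabolic subgroups. Since $T$ is simple, $B=\Alt(2^a)$ and $T=\Alt(2^a-1)$. The $2$-group $B_v$ is transitive on the $2^a$ points, with point stabiliser $H$. So $h$ fixes $|N_{B_v}(H):H|$ points, and this is a proper divisor of $2^a$. Thus $h$ moves at least $2^{a-1}$ points, contrary to hypothesis.

Hence $M\cap T=1$, and $M$ is a nontrivial irreducible $\mathbb F_2T$-module of dimension $a$. Let $\Sigma$ be the quotient of $\Ga$ by the orbits of $M$. It has more than one vertex, as $|T|$ is not a power of $2$. So $T$ acts on $\Sigma$ faithfully, and transitively on vertices and edges. By edge-transitivity the valency of $\Sigma$ divides $4$, and it equals $4$ because $\Aut(\Sigma)$ is insoluble. Therefore the neighbours of a vertex of $\Ga$ lie in distinct $M$-orbits, and $M$ is semiregular by connectivity. It follows that the stabiliser in $T$ of a vertex of $\Sigma$ has order $2^{a+1}$. By Lemma~\ref{lem:module}, $(\Sigma,T)\notin\OG(4)$, so $T$ is arc-transitive on $\Sigma$.

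As the stabilisers are $2$-groups, we can divide the neighbours of each vertex of $\Sigma$ into two pairs in a $T$-invariant way. Form a digraph whose vertices are the $(x,P)$, where $P$ is one of the two pairs at the vertex $x$. It has an arc $(x,P)\to(y,Q)$ whenever $y\in P$ and $x\notin Q$. The reverse of an arc is never an arc, and $T$ is transitive on the vertices and on the arcs of this digraph. Its underlying graph $\Delta$ is a double cover of $\Sigma$, and is connected since $T$ has no subgroup of index $2$. Thus $(\Delta,T)\in\OG(4)$ with vertex stabilisers of order $2^a$. This contradicts Lemma~\ref{lem:module}.
\end{proof}

\section{Expanding sets}

For a vector $v$ in a unitary representation of a finite group $X$, and for $Y\subseteq X$, put $\delta(Y,v)=\max_{y\in Y}\|vy-v\|$. We call $S\subseteq X$ \emph{$K$-expanding} if $\delta(X,v)\leq K\delta(S,v)$ for all unitary representations and all $v$. Such a set generates $X$, and its image in any quotient is $K$-expanding. If $v'$ is the component of $v$ orthogonal to the fixed vectors, then averaging over $X$ gives
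\begin{equation}\label{eq:avg}
\|v'\|\leq\delta(X,v)\leq2\|v'\|.
\end{equation}

\begin{lemma}\label{lem:exp}
Let $S\subseteq X$ with $|S|\leq L$.
\begin{enumerate}
\item[(a)] If $\Cay(X,S\cup S^{-1})$ is an $\eps$-expander, then $S$ is $\sqrt{2/\eps}$-expanding. If $S$ is $K$-expanding, then this graph is a $1/(4LK^2)$-expander.
\item[(b)] If $X$ is perfect and the image of $S$ in $X/Z(X)$ is $K$-expanding, then $S$ is $6K\sqrt L$-expanding.
\item[(c)] If $C(h,g)$ is an $\eps$-expander, then so is $\Ga(h,g)$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) With $S^\pm=S\cup S^{-1}$, the graph is an $\eps$-expander if and only if $\sum_{s\in S^\pm}\|vs-v\|^2\geq2\eps|S^\pm|\,\|v'\|^2$ for all unitary representations and all $v$. Now apply \eqref{eq:avg}.

(b) Let $v$ be a unit vector in a nontrivial irreducible representation $\pi$, of dimension $m\geq2$. Then $\pi\otimes\bar\pi$ is a representation of $X/Z(X)$, and the projection of $v\otimes\bar v$ to its line of fixed vectors has norm $m^{-1/2}$. By \eqref{eq:avg},
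\[
2\delta(S,v)\geq\delta(S,v\otimes\bar v)\geq\frac1{\sqrt2K}.
\]
Summing over irreducible constituents gives $\sum_{s\in S}\|vs-v\|^2\geq\|v'\|^2/(8K^2)$ in every representation. Now apply \eqref{eq:avg} again.

(c) Let $f$ be a real function with sum zero on the vertices of $\Ga(h,g)$, and put $\tilde f(x)=f(\langle h\rangle x)$. Let $D$ be the sum of the squared differences of $f$ along edges. The edges are the pairs $\{\langle h\rangle x,\langle h\rangle gx\}$, each occurring for one $x\in T$. So $D$ is also the sum of the squared differences of $\tilde f$ along the edges $\{x,hx\}$ and $\{x,gx\}$ of $C(h,g)$. Hence $D\geq3\eps\|\tilde f\|^2\geq4\eps\|f\|^2$.
\end{proof}

\section{Alternating groups and classical groups of large dimension}\label{sec:large}

In this section $T$ is $\Alt(n)$, or a simple classical group whose natural module $V$ has dimension $n$. We use one language for all cases.

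If $V$ carries an alternating, hermitian or quadratic form, then the words subspace, isometry, nondegenerate and hyperbolic have their usual meaning. We regard odd-dimensional orthogonal groups in characteristic $2$ as symplectic groups, so the sesquilinear form on $V$ is always nondegenerate.

If $T=\PSL_n(q)$, we use the natural pairing of $V$ with $V^*$. A subspace is then a pair $(U_1,U_2)$ with $U_1\leq V$ and $U_2\leq V^*$, and its dimension is the larger of the two dimensions. An isometry is a pair of linear bijections preserving the pairing. A nondegenerate subspace amounts to an ordinary subspace of $V$ with a chosen complement.

If $T=\Alt(n)$, then $V$ is the set of points. Subspaces are subsets and are all nondegenerate, isometries are bijections, dimension is cardinality, and $\perp$ is disjoint union. In these last two cases hyperbolic means nondegenerate of even dimension.

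For nondegenerate $U$, let $I(U)$ be the isometry group of $U$, acting trivially on $U^\perp$, and let $X(U)$ be its derived subgroup. Thus $T=X(V)/Z(X(V))$. We need two standard facts, see \cite[Chapter 2]{KL}.
\begin{enumerate}
\item[(G1)] Every isometry between subspaces of a nondegenerate $U$ extends to an element of $I(U)$. A hyperbolic space of dimension $2m$ contains an isometric copy of every subspace of dimension at most $m$.
\item[(G2)] If $U$ is nondegenerate and $\dim U\geq10$, then $X(U)$ is perfect, $X(U)/Z(X(U))$ is a simple alternating or classical group, and $X(U)=X(V)\cap I(U)$. Moreover $I(U)=X(U)I(P)$ for every hyperbolic plane $P\leq U$.
\end{enumerate}

\begin{lemma}\label{lem:prod}
Let $A,B,C$ be mutually orthogonal nondegenerate subspaces, with $B$ hyperbolic and $\dim B\geq\max\{10,2\dim C+2\}$. Then
\[
X(A\perp B\perp C)=X(A\perp B)\,X(B\perp C)\,X(A\perp B).
\]
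\end{lemma}

\begin{proof}
Let $x\in X(A\perp B\perp C)$, and write $B=B'\perp P$ with $P$ a hyperbolic plane. The projection of $Cx$ to $A\perp B$ (for sets, the intersection) has dimension at most $\dim C$. By (G1), some $y\in I(A\perp B)$ maps it into $B'$. Multiplying $y$ by an element of $I(P)$, we may assume that $y\in X(A\perp B)$. Now $Cxy\leq B\perp C$, so there is $z\in I(B\perp C)$ such that $xyz$ is the identity on $C$. In the same way we may assume that $z\in X(B\perp C)$. Then $xyz\in X(A\perp B)$ by (G2).
\end{proof}

By \cite{KLN} and Lemma~\ref{lem:exp}(a), there are absolute constants $K$ and $L$ such that every simple alternating or classical group has a $K$-expanding set of at most $L$ elements. Put
\[
J=4L+5,\qquad m_j=20\cdot2^j\quad(1\leq j\leq J),\qquad k=3m_J .
\]
Fix an absolute constant $n_1$ such that $b=2\lfloor(n-2)/2k\rfloor$ is at least $4k+4$ for all $n\geq n_1$.

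\begin{construction}\label{con:large}
Let $n\geq n_1$. Write
\[
V=B_0\perp\dots\perp B_{k-1}\perp W,
\]
where the \emph{blocks} $B_i$ are hyperbolic of dimension $b$. Then $\dim W\leq2k+1\leq b/2-1$.

\smallskip\noindent\emph{The element $g$.} By (G1), $B_0=W'\perp B'$ with $W'$ isometric to $W$. Put $B_k=W\perp B'$, which is isometric to $B_0$ and orthogonal to $B_1,\dots,B_{k-1}$. Choose $g\in I(V)$ with $B_ig=B_{i+1}$ for $0\leq i<k$. Multiplying on the left by an element of $I(B_0)$, we may assume that $g\in X(V)$.

\smallskip\noindent\emph{The involutions $t_j$.} For $0\leq i\leq k-3$ put $D_i=B_i\perp\dots\perp B_{i+3}=D_0g^i$. Put $R=B_0\perp\dots\perp B_{19}$. The symmetric group on $\{0,\dots,19\}$ embeds in $I(R)$, a permutation $\pi$ acting on $B_i$ as $g^{\pi(i)-i}$. The even permutations lie in $X(R)$. Number the subspaces $D_0,D_4,D_8,D_{12},D_{16}$ from $1$ to $5$. Permuting them, while preserving the order of the four blocks in each, gives a subgroup $\Sym(5)$ of $X(R)$. In this subgroup let
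\[
t_1=(1\,2),\quad t_2=(1\,3),\quad t_3=(1\,4),\quad t_4=(1\,5).
\]
Every element of a simple group is a commutator \cite{LOST}. So by (G2) and Lemma~\ref{lem:exp}(b) there are $x_i,y_i\in X(D_0)$, for $1\leq i\leq L$, such that the elements $s_i=[x_i,y_i]$ form a $6K\sqrt L$-expanding set of $X(D_0)$. Let $t_5,\dots,t_{J-1}$ be the $4L$ involutions $t_1^{x_i},t_2^{x_i},t_3^{y_i},t_4^{y_i}$, with repetitions allowed. Let $t_J$ be the permutation $(B_0\,B_1)(B_2\,B_3)(B_4\,B_5)(B_6\,B_7)$ of the blocks.

\smallskip\noindent\emph{The element $h$.} For $0\leq m\leq k-20$ call $Rg^m$ the \emph{window at $m$}. Windows at distinct multiples of $20$ are orthogonal. Put
\[
h=\prod_{j=1}^J t_j^{\,g^{m_j}}.
\]
\end{construction}

The factors of $h$ act on orthogonal windows, so $h$ is an involution. It acts trivially outside $20J<k/2$ blocks, so its image in $T$ is an involution too. We write $h_c=h^{g^c}$ and $c_j=m_J-m_j$.

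\begin{lemma}\label{lem:large1}
The set $\{h,g\}$ is $K'$-expanding in $X(V)$, for an absolute constant $K'$.
\end{lemma}

\begin{proof}
The element $h_{c_i}$ is the product of the conjugates of $t_1,\dots,t_J$ placed in the windows at $m_J+m_l-m_i$, for $1\leq l\leq J$. If $i\neq j$, then $2^l-2^i=2^{l'}-2^j$ only when $l=i$ and $l'=j$. So $h_{c_i}$ and $h_{c_j}$ have just one window in common, namely the window at $m_J$, and
\begin{equation}\label{eq:comm}
[h_{c_i},h_{c_j}]=[t_i,t_j]^{g^{m_J}}\qquad(i\neq j).
\end{equation}
Put $u=[t_1,t_2]$ and $u'=[t_3,t_4]$. These are $3$-cycles of $\Sym(5)$, on $\{1,2,3\}$ and $\{1,4,5\}$ respectively. By \eqref{eq:comm}, each of $u$, $u'$, $u^{x_i}$ and $(u')^{y_i}$ is a word of bounded length in $h$ and $g$. Hence so are
\[
u^{-1}u^{x_i}=(x_i^{-1})^u\,x_i\qquad\text{and}\qquad(u')^{-1}(u')^{y_i}=(y_i^{-1})^{u'}y_i .
\]
The three subspaces $D_0$, $D_0u$, $D_0u'$ are mutually orthogonal, so the commutator of these two elements is $s_i$.

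It follows that, for $0\leq m\leq k-3$, the group $X(D_m)=X(D_0)^{g^m}$ has a $6K\sqrt L$-expanding set consisting of words of bounded length. By the triangle inequality, $\delta(X(D_m),v)=O(\delta(\{h,g\},v))$ for every vector $v$ in a unitary representation of $X(V)$.

Starting from $D_0$, adjoin $B_4,\dots,B_{k-1}$ and finally $W$. At each step apply Lemma~\ref{lem:prod}, with $C$ the new summand and $B$ the sum of the three preceding blocks. Each time $B\perp C$ lies in some $D_m$, and at the last step this holds because $W\leq B_k$. So every element of $X(V)$ is a product of at most $2^k$ elements of the groups $X(D_m)$. The lemma follows.
\end{proof}

\begin{lemma}\label{lem:large2}
The image of $(h,g)$ in $T$ is an asymmetric $(2,*)$-pair. If $T=\Alt(n)$ then $h$ moves fewer than $n/2$ points.
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:large1} and the remarks before it, only asymmetry remains to be proved.

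Suppose that the pair is reversible. Following the reversing automorphism by conjugation by $g^{c_1+c_2}$, we obtain an automorphism of $T$ which maps $h_c$ to $h_{c_1+c_2-c}$ for all $c$. It inverts $z=[h_{c_1},h_{c_2}]=u^{g^{m_J}}$, and it maps $h_{c_3}$ to $h_{m_J+40}$. Now $[z,h_{c_3}]=[u,t_3]^{g^{m_J}}$ is nontrivial in $T$. But $z$ commutes with $h_{m_J+40}$, whose windows lie among the blocks $B_i$ with $m_J+80\leq i<k$. This is a contradiction.

For $x\in X(V)$ let $e(x)$ be the largest dimension of an eigenspace of $x$ on the natural module, taken over the algebraic closure. If $T=\Alt(n)$, let $e(x)$ be the number of fixed points. Then $e$ is well defined on $T$ and is invariant under inversion. It is invariant under $\Aut(T)$, since for large $n$ all automorphisms come from permutations, semilinear maps or duality \cite[Theorem 2.1.4]{KL}.

For $i\leq k-2$, the $B_{i+1}$-component of $vg$ is the image under $g$ of the $B_i$-component of $v$. So an eigenvector of $g$ with a given eigenvalue is determined by its components in $B_0$ and $W$. In the alternating case $g$ fixes no point outside $W$. Thus $e(g)<2b$ in all cases. On the other hand, the factor of $h$ coming from $t_J$ acts as $g^{-1}$ on four blocks, so $hg$ is the identity on these blocks. Hence $e(hg^{-1})=e(hg)\geq4b$, and the pair is not self-dual.
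\end{proof}

\section{Groups of bounded rank}\label{sec:bounded}

In this section $\bG$ is a simple algebraic group of adjoint type and rank at most $r$ over $\overline{\mathbb F}_p$, and $T=(\bG^F)'$ is simple, where $F$ is a Steinberg endomorphism. Implied constants depend only on $r$, and $|T|$ is assumed to be large. We embed $\bG$ by its adjoint representation $\Ad$, and degrees of polynomials refer to the matrix entries. We use the following published results.

\begin{enumerate}
\item[(L1)] (See \cite[Sections 1.15, 2.2 and 2.5]{GLS}.) A bijective endomorphism $\varphi$ of $\bG$ is the composite of an automorphism, a standard Frobenius map raising entries to a power $Q=p^a\geq1$, and possibly the special isogeny of $B_2$, $F_4$ or $G_2$. Its \emph{level} $q(\varphi)$ is $Q$, or $Q\sqrt p$ if the special isogeny occurs. Thus $\varphi$ has degree $O(q(\varphi))$. If $q(\varphi)=1$ then $\varphi$ is an automorphism. Otherwise it is a Steinberg endomorphism, and $|(\bG^\varphi)'|$ is within a constant factor of $q(\varphi)^{\dim\bG}$. Put $q=q(F)$. Each $\alpha\in\Aut(T)$ is induced by some $\varphi$ with $q(\varphi)<q$, and then $\varphi^{-1}F$ is an endomorphism of level $q/q(\varphi)$ inducing $\alpha^{-1}$. So $\alpha$ or $\alpha^{-1}$ is induced by an endomorphism of level at most $\sqrt q$.

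\item[(L2)] (Larsen and Pink \cite[Theorem 0.5]{LP}.) There is a representation $\rho$ of $\bG$, defined over $\mathbb Z$ and depending only on the root system, with the following property. If a finite subgroup $H$ has the same invariant subspaces as $\bG$, then $(\bG^\varphi)'\leq H\leq\bG^\varphi$ for some Steinberg endomorphism $\varphi$.

\item[(L3)] (Landazuri and Seitz \cite{LS}.) There is $\kappa_0=\kappa_0(r)>0$ such that nontrivial complex representations of $T$ have dimension at least $|T|^{\kappa_0}$. In particular, proper subgroups have index at least $|T|^{\kappa_0}$.

\item[(L4)] (The Bourgain--Gamburd theorem \cite[Theorem 1.4.2]{Tao}, whose other hypotheses hold by (L3) and the product theorem \cite{BGT,PS}.) Let $\mu$ be the uniform measure on a symmetric generating set $S$ of $T$. Suppose that, for some even $n\leq\Lambda\log|T|$, we have $\mu^{*n}(H)<|T|^{-\kappa}$ for all proper subgroups $H$. Then $\Cay(T,S)$ is an $\eps$-expander, where $\eps>0$ depends only on $r$, $|S|$, $\Lambda$ and $\kappa>0$.
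\end{enumerate}

The next estimate is of a familiar kind, compare \cite{BGGT}.

\begin{lemma}\label{lem:count}
A polynomial of degree at most $D$ which is not identically zero on $\bG$ vanishes on a proportion $O(D/q)$ of $T$.
\end{lemma}

\begin{proof}
Its zero set $Z$ in $\bG$ has degree $O(D)$ and dimension less than $\dim\bG$. The finite set $Z\cap\bG^F$ is cut out on $Z$ by equations of degree $O(q)$. By B\'ezout's inequality \cite[Proposition 2.3]{HS} it has $O(Dq^{\dim\bG-1})$ points.
\end{proof}

Replacing $\rho$ by $\rho\oplus\Ad$, we assume that $\rho$ is faithful. For a subgroup $H$ let $\cE(H)$ be the algebra spanned by $\rho(H)$, and put $E=\dim\cE(\bG)=O(1)$. By Lemma~\ref{lem:count}, $\cE(T)=\cE(\bG)$. The conclusion of (L2) holds whenever $H$ is finite and $\cE(H)=\cE(\bG)$.

\subsection{Girth and expansion}
Let $S$ be a symmetric generating set of $T$. For a measure $\nu$ on a $T$-set, put $\partial\nu=\sum_{s\in S}\|\nu-\nu^s\|_1$.

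\begin{lemma}\label{lem:descent}
Let $\Omega$ be a transitive $T$-set with $|\Omega|>1$. Suppose that $\Omega$ carries a probability measure $\nu$, supported on at most $N$ points, with $\partial\nu\leq6^{-E}/2$. Then the regular $T$-set carries a probability measure $\nu'$, supported on at most $N^{2^E}$ points, with $\partial\nu'\leq1/2$.
\end{lemma}

\begin{proof}
Let $H$ be a point stabiliser, and suppose that $H\neq1$. We claim that $\Omega$ has a $T$-invariant equivalence relation, with more than one class, such that
\begin{equation}\label{eq:drop}
\dim\cE(T_\omega\cap T_{\omega'})<\dim\cE(H)\quad\text{for inequivalent }\omega,\omega'.
\end{equation}

If $\cE(H)\neq\cE(T)$, call $\omega$ and $\omega'$ equivalent when $\cE(T_\omega)=\cE(T_{\omega'})$. Then \eqref{eq:drop} is clear. If there were only one class, then $\{x\in T\mid\rho(x)\in\cE(H)\}$ would be a proper normal subgroup of $T$ containing $H$, which is impossible.

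If $\cE(H)=\cE(T)$, take $\varphi$ as in (L2) and put $H_1=T\cap\bG^\varphi$. Then $H_1\neq T$, for otherwise $T=T'\leq(\bG^\varphi)'\leq H$. Call $Hx$ and $Hy$ equivalent when $H_1x=H_1y$. Let $x\in T\setminus H_1$. If $y\in H\cap H^x$, then $\varphi$ fixes both $y$ and $xyx^{-1}$, so $y$ commutes with $z=x^{-1}\varphi(x)\neq1$. As $\bG$ has trivial centre, $\rho(z)$ commutes with $\cE(H\cap H^x)$ but not with $\cE(\bG)$. This gives \eqref{eq:drop} and proves the claim.

Suppose now only that $\partial\nu\leq1/2$. Each class is moved by some element of $S$, so a class of measure greater than $2/3$ would force $\partial\nu>2/3$. There is therefore no such class, and the inequivalent pairs have $(\nu\times\nu)$-measure at least $1/3$. Also $\partial(\nu\times\nu)\leq2\partial\nu$, and $\partial$ is additive over $T$-orbits. Hence there is a $T$-orbit of inequivalent pairs on which the normalised restriction $\nu_1$ of $\nu\times\nu$ satisfies $\partial\nu_1\leq6\partial\nu$. Its support has at most $N^2$ points.

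Replace $(\Omega,\nu)$ by this orbit and $\nu_1$, and repeat. By \eqref{eq:drop}, the stabiliser becomes trivial after at most $E$ steps.
\end{proof}

\begin{proof}[Proof of Theorem~$\ref{thm:girth}$]
Let $\Cay(T,S)$ be as in the statement, so that $|S|=d$. We may assume that $|T|$ is large in terms of $r$, $d$ and $c$.

We first bound from below the support of any probability measure $\nu'$ on $T$ with $\partial\nu'\leq1/2$. Integrating over the level sets of $\nu'$, we find a nonempty level set $Y$ with $\sum_{s\in S}|Y\triangle Ys|\leq|Y|/2$. The subgraph induced on $Y$ has average degree at least $5/2$ and girth at least $c\log|T|$. By the Moore bound for irregular graphs \cite{AHL},
\begin{equation}\label{eq:moore}
|\operatorname{supp}\nu'|\geq|Y|\geq(3/2)^{(c\log|T|)/2-1}\geq\tfrac23|T|^{c/5}.
\end{equation}

Choose $\eta>0$ with $2^E\eta\log d\leq c/7$, and put $n=2\lceil\eta\log|T|\rceil$. Choose $\kappa>0$ with $2d\sqrt{\kappa/\eta}\leq6^{-E}/2$. By (L4) it suffices to show that $\mu^{*n}(H)<|T|^{-\kappa}$ for all proper subgroups $H$. Suppose that this fails for some $H$.

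Let $P$ be the operator of the random walk on the set of right cosets of $H$. Let $P_B$ be its compression to the ball $B$ of radius $n/2$ about the coset $H$. Closed walks of length $n$ starting at $H$ stay in $B$, so $\|P_B\|^n\geq\mu^{*n}(H)$ and $\|P_B\|\geq1-\kappa/(2\eta)$. By the Perron--Frobenius theorem there is a unit vector $f\geq0$, supported on $B$, with $\langle Pf,f\rangle=\|P_B\|$. Then
\[
\sum_{s\in S}\|f-f^s\|_2^2=2d\,(1-\langle Pf,f\rangle)\leq d\kappa/\eta .
\]
By the Cauchy--Schwarz inequality, the probability measure $\nu=f^2$ satisfies $\partial\nu\leq2\sum_s\|f-f^s\|_2\leq2d\sqrt{\kappa/\eta}$. Its support has at most $d^2|T|^{\eta\log d}$ points. Lemma~\ref{lem:descent} now gives a probability measure $\nu'$ on $T$ with $\partial\nu'\leq1/2$, supported on at most $d^{2^{E+1}}|T|^{c/7}$ points. This contradicts \eqref{eq:moore}.
\end{proof}

\subsection{Random pairs}

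\begin{lemma}\label{lem:nolaw}
Let $h\in\bG$ be an involution. For every nontrivial element $w$ of the free product $Z_2*\mathbb Z$ there is $x\in\bG$ with $w(h,x)\neq1$. There is also $x\in\bG$ such that $\Ad(hh^x)$ has an eigenvalue other than $\pm1$.
\end{lemma}

\begin{proof}
Let $\mathbf B$ be a Borel subgroup and let $\mathbf P_i$ be the minimal parabolic subgroups properly containing it. Let $\mathbf K_i\leq\mathbf B$ be the kernel of the action of $\mathbf P_i$ on the projective line $\mathbf P_i/\mathbf B$. If the nonempty set $h^{\bG}\cap\mathbf B$ lay in every $\mathbf K_i$, then it would be normalised by every $\mathbf P_i$, and so by $\bG$. This is impossible. After conjugating, we may therefore assume that $h$ lies in some $\mathbf P_i$ and has nontrivial image in $\mathbf P_i/\mathbf K_i\cong\PGL_2(\overline{\mathbb F}_p)$.

Choose coordinates in which this image is represented by a matrix $\bar h$ with four nonzero entries, and take $\bar x=\operatorname{diag}(t,t^{-1})$. Up to conjugacy, $w$ is $h$, a nonzero power of $x$, or $x^{a_1}h\cdots x^{a_m}h$ with all $a_i\neq0$. The first two cases are clear. In the third, the trace of $w(\bar h,\bar x)$ is a Laurent polynomial in $t$. Its coefficient in degree $\sum|a_i|$ is a product of entries of $\bar h$, so the trace is not constant, whereas the determinant is constant. Hence, for a suitable $t$, the image of $w(\bar h,\bar x)$ in $\PGL_2$ is semisimple of order greater than $2$. This proves the first assertion. The second follows by taking $w=hx^{-1}hx$, since $\Ad$ is faithful.
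\end{proof}

\begin{proposition}\label{prop:random}
Let $h$ be an involution of $T$, and choose $g\in T$ uniformly at random. With probability $1-o(1)$ as $|T|\to\infty$, uniformly in $h$, the following hold.
\begin{enumerate}
\item[(a)] $T=\langle h,g\rangle$, and $C(h,g)$ has girth at least $\frac12\log_2q$.
\item[(b)] The pair $(h,g)$ is not self-dual.
\item[(c)] If $h$ belongs to some $(2,*)$-pair which is not reversible, then $(h,g)$ is not reversible.
\end{enumerate}
\end{proposition}

\begin{proof}
By Lemmas~\ref{lem:count} and~\ref{lem:nolaw}, a nontrivial word of length $\ell$ in $Z_2*\mathbb Z$ is trivial at $(h,g)$ with probability $O(\ell/q)$. There are $O(\sqrt q)$ reduced words of length at most $\frac12\log_2q$. This proves the assertion about girth.

By (L1) and (L3), there is $\kappa_1=\kappa_1(r)\in(0,\frac12]$ such that $q(\varphi)\leq q^{1-\kappa_1}$ whenever $(\bG^\varphi)'$ is a proper subgroup of $T$. Let $\chi(x)$ be the characteristic polynomial of $\Ad(x)$. It is invariant under inversion and under automorphisms of $\bG$. As $\varphi$ runs over the bijective endomorphisms of level at most $q^{1-\kappa_1}$, we therefore obtain only $O(\log q)$ functions $\chi\circ\varphi$. Their coefficients have degree $O(q^{1-\kappa_1})$. Consider the equations
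\begin{equation}\label{eq:bad}
\chi(\varphi(x))=\chi(hx)\quad(q(\varphi)\geq1),\qquad\quad\chi(\varphi(x))=\chi(x)\quad(q(\varphi)>1).
\end{equation}
The first is not an identity on $\bG$. Indeed, by Lemma~\ref{lem:nolaw} it fails at some conjugate of $h$, where the left side has only the roots $\pm1$. If the second were an identity, then $\chi\circ\varphi^2=\chi$. Each coefficient $f$ of $\chi$ would then satisfy $f^Q=f$, with $Q=q(\varphi)^2>1$ a power of $p$. So $\chi$ would be constant on the irreducible variety $\bG$, which it is not. By Lemma~\ref{lem:count}, the probability that $g$ satisfies one of the equations \eqref{eq:bad} is $O(q^{-\kappa_1}\log q)$. We assume from now on that it satisfies none.

We shall twice use the following observation. If two elements generate a finite group of matrices, then the spans of the words of length at most $\ell$ increase strictly with $\ell$ until they reach the span of the group. So words of length bounded in terms of the size of the matrices already span it.

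By \cite{GK} there is $g_0$ with $T=\langle h,g_0\rangle$. Some $E$ words of bounded length in $\rho(h)$ and $\rho(g_0)$ are linearly independent. Applying Lemma~\ref{lem:count} to a minor which witnesses this, we see that $\cE(\langle h,g\rangle)=\cE(\bG)$ with probability $1-O(1/q)$. In that case $(\bG^\varphi)'\leq\langle h,g\rangle\leq\bG^\varphi$ for a Steinberg endomorphism $\varphi$. If $\langle h,g\rangle\neq T$, then $q(\varphi)\leq q^{1-\kappa_1}$ and $g$ satisfies the second equation in \eqref{eq:bad}. This proves (a).

Suppose that $\alpha\in\Aut(T)$ fixes $h$ and maps $g$ to $hg$ or $hg^{-1}$. Then $\alpha^{-1}$ maps $g$ to $hg$ or $g^{-1}h$. All these elements have the same image under $\chi$. By (L1), $g$ satisfies the first equation in \eqref{eq:bad} for some $\varphi$ of level at most $\sqrt q$. This proves (b).

Suppose that $\alpha\in\Aut(T)$ fixes $h$ and inverts $g$. Then so does $\alpha^{-1}$. By (L1) and the second equation in \eqref{eq:bad}, one of them is induced by an automorphism of $\bG$. Hence
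\begin{equation}\label{eq:rev}
\chi(w(h,g))=\chi(w(h,g^{-1}))\quad\text{for all words }w.
\end{equation}
Now let $(h,g_1)$ be a $(2,*)$-pair which is not reversible. The elements $(h,h)$ and $(g_1,g_1^{-1})$ generate a subdirect subgroup of $T\times T$ which is not the graph of an automorphism. So they generate $T\times T$. Up to sign, the coefficients of $\chi$ are traces on exterior powers of the adjoint module. Thus $\chi(y)-\chi(z)$ depends linearly on the matrix of $(y,z)$ in a representation of $T\times T$ of bounded dimension. It is not identically zero, as $T$ contains elements which are not unipotent. By the observation above, some word $w$ of bounded length satisfies $\chi(w(h,g_1))\neq\chi(w(h,g_1^{-1}))$. By Lemma~\ref{lem:count}, \eqref{eq:rev} holds with probability $O(1/q)$. This proves (c).
\end{proof}

\section{Proof of Theorems~\ref{thm:hat} and~\ref{thm:cubic}}

Let $n_1$ be as in Section~\ref{sec:large}, and put $r=\max\{n_1,8\}$. By the classification of the finite simple groups, all but finitely many simple groups $T$ are of one of the following kinds.
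\begin{enumerate}
\item[(i)] $T$ is alternating of degree at least $n_1$, or classical of dimension at least $n_1$.
\item[(ii)] $T$ is of Lie type of rank at most $r$, is not alternating, and is large enough for the results of Section~\ref{sec:bounded} to apply.
\end{enumerate}

In case (i), take the pair in Construction~\ref{con:large}. By Lemmas~\ref{lem:large1} and~\ref{lem:exp}(a), $C(h,g)$ is an $\eps$-expander for an absolute constant $\eps>0$. By Lemma~\ref{lem:large2} the pair is asymmetric, and in the alternating case $h$ moves fewer than half of the points.

In case (ii), suppose first that $T$ is not $\PSL_2(q)$, $\PSL_3(q)$ or $\PSU_3(q)$. By the theorem of Leemans and Liebeck \cite{LL}, we can choose an involution $h$ belonging to a $(2,*)$-pair which is not reversible. For the three exceptional families let $h$ be any involution. Choose $g$ as in Proposition~\ref{prop:random}. Since $|T|\leq q^{O(1)}$, the girth of $C(h,g)$ is at least $c\log|T|$ for an absolute constant $c>0$. By Theorem~\ref{thm:girth}, $C(h,g)$ is an $\eps$-expander for an absolute constant $\eps>0$. Outside the three families the pair is asymmetric.

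Each of the finitely many remaining groups has a $(2,*)$-pair by \cite{GK}, and the corresponding graph $C(h,g)$ is connected. After decreasing $\eps$, these graphs are $\eps$-expanders too. By Lemma~\ref{lem:exp}(c), all the graphs $\Ga(h,g)$ are also $\eps$-expanders. This proves Theorem~\ref{thm:cubic}.

For Theorem~\ref{thm:hat}, choose $n_0\geq11664!$ so that every simple group of order greater than $n_0$ is of kind (i) or (ii). If (c) holds, then Proposition~\ref{prop:aut} applies to the pair chosen above, and this gives (b). Clearly (b) implies (a). If (a) holds for a graph $\Ga$, then $(\Ga,T)\in\OG(4)$ and $\Ga$ is not arc-transitive, so (c) follows from Proposition~\ref{prop:exc}. \qed

\end{document}
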